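\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\title{Crystallisation for anisotropic Riesz energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study particles in $\R^d$ that repel each other through an anisotropic Riesz potential $|x|^{-s}\Psi(x/|x|)$. For every $d\geq2$ and every $s\in(0,d)$, including the Coulomb exponent in three dimensions, we construct a non-empty open set of profiles $\Psi$ for which the system crystallises. A lattice is the unique periodic ground state, and minimisers of the confined $N$-particle energy converge to this lattice around all but $o(N)$ particles. Every lattice arises in this way. The proof shows that averaging a potential over shears can make the linear programming bound sharp, and that sharpness survives perturbations of the profile.
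\end{abstract}

\maketitle

\section{Introduction}

Long-range forces that depend on direction occur, for instance, between defects in a solid. A basic model for $N$ particles subject to such forces is the energy
\begin{equation}\label{HN}
H_N(x_1,\dots,x_N):=\sum_{i\neq j}W(x_i-x_j)+N\sum_{i=1}^NV(x_i),\qquad x_i\in\R^d,
\end{equation}
where $d\geq 2$, the confinement $V$ is continuous and tends to $+\infty$ at infinity, and
\begin{equation}\label{pot}
W(x):=\frac1{|x|^s}\Psi\Big(\frac x{|x|}\Big),\qquad s\in(0,d).
\end{equation}
The profile $\Psi$ is smooth, even and positive on $\mathbb S^{d-1}$, and $W(0)=+\infty$. To leading order in $N$, minimisers of \eqref{HN} are described by the mean-field energy
$$
I(\mu):=\int(W\ast\mu)\,d\mu+\int V\,d\mu
$$
on probability measures.

For $V(x)=|x|^2$ the minimiser of $I$ is explicit. Following \cite{MRS,CS,MMRSV}, Frank, Mateu, Mora, Rondi, Scardia and Verdera \cite[Theorem~1.1]{FMMRSV} proved that, if $\wh W>0$ and $s\in[d-3,d)\cap(0,5]$, then it has the density
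\begin{equation}\label{ell}
\rho(x)=c\,(1-|Bx|^2)^{\frac{s+2-d}2}\quad\text{on the ellipsoid }\{|Bx|<1\},
\end{equation}
for some invertible matrix $B$. This determines how many particles lie in each region, but not how they are arranged there.

One expects the arrangement to be periodic. For the isotropic potential, $\Psi\equiv1$, this is the crystallisation conjecture for Riesz gases, see \cite{BL,Lewin}. It has been proved in special dimensions, such as $1$, $8$ and $24$ \cite{CK,CKMRV,PS2}. To our knowledge it is open for every $s$ when $d=3$.

In this paper we prove crystallisation in every dimension and for every $s\in(0,d)$, for an open set of profiles. We write $e_W(X)$ for the energy per particle of a periodic configuration $X$ of density one in a uniform neutralising background. It is given by Ewald's formula \eqref{ewald}. Our main result is the following.

\begin{theorem}\label{main}
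Let $d\geq2$ and $s\in(0,d)$. There is a non-empty set $\U$, open in the space of even functions in $C^\infty(\mathbb S^{d-1})$, with the following property. For every $\Psi\in\U$ the functions $W$ and $\wh W$ are strictly positive, and there is a lattice $\Lambda_\Psi$ of density one such that
$$
e_W(X)\geq e_W(\Lambda_\Psi)
$$
for every periodic configuration $X$ of density one, with any period and any number of points per cell. Equality holds only if $X$ is a translate of $\Lambda_\Psi$.

Moreover, every lattice $\Lambda$ of density one equals $\Lambda_\Psi$ for some $\Psi\in\U$ that is invariant under all orthogonal symmetries of $\Lambda$.
\end{theorem}

For example, the body-centred cubic lattice is the ground state of a potential in $\R^3$ with Coulomb homogeneity and cubic symmetry.

For the same profiles we describe the minimisers of \eqref{HN}, where no periodicity is imposed. We make the following assumption on the mean-field problem.

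\smallskip
\noindent\textbf{(H)} There are a constant $C_V$, a bounded open set $O$, and a probability density $\rho$, continuous and positive in $O$ and zero outside $O$, such that
\begin{equation}\label{EL}
U:=W\ast\rho+\tfrac12V-C_V\geq0\ \text{ in }\R^d,\qquad U=0\ \text{ in }O,
\end{equation}
and $\rho\in L^q$ for some finite $q\geq2$ with $q>d/(d-s)$.
\smallskip

Conditions \eqref{EL} are the Euler-Lagrange conditions for $I$. For $V(x)=|x|^2$ they are verified in \cite{FMMRSV} by the density \eqref{ell}. Hence (H) holds for the quadratic confinement for all $s\in(0,d)$ if $d=2,3$, and whenever $d-2\leq s<d$ and $s\leq5$.

\begin{theorem}\label{part}
Let $\Psi\in\U$ and assume {\rm(H)}. Then, as $N\to\infty$,
\begin{equation}\label{exp}
\min H_N=N^2I(\rho)+N^{1+\frac sd}\,e_W(\Lambda_\Psi)\int\rho^{1+\frac sd}\,dx+o(N^{1+\frac sd}).
\end{equation}
Let $(x_1,\dots,x_N)$ minimise $H_N$ up to an error $o(N^{1+s/d})$, let $R>0$, and let $\ep>0$ be small enough. Then for all but $o(N)$ indices $i$ we have $x_i\in O$, and the points
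$$
z_{ij}:=(N\rho(x_i))^{1/d}(x_j-x_i),\qquad j=1,\dots,N,
$$
have the following two properties. Each $z_{ij}$ in the ball $B_R$ is within $\ep$ of $\Lambda_\Psi$, and each point of $\Lambda_\Psi\cap B_R$ is within $\ep$ of exactly one $z_{ij}$.
\end{theorem}

In a quadratic confinement the minimisers are thus identified at both scales. They fill an ellipsoid with the density \eqref{ell}, and they are locally dilates of one lattice, with the same orientation throughout.

For the isotropic potential with $d-2\leq s<d$, expansions to the order of \eqref{exp} are due to Sandier and Serfaty \cite{SS}, Rougerie and Serfaty \cite{RS}, and Petrache and Serfaty \cite{PS1}. There the coefficient is an infimum over infinite configurations. In dimensions $8$ and $24$ it was identified in \cite{PS2}, by means of the universal optimality theorem of Cohn, Kumar, Miller, Radchenko and Viazovska \cite{CKMRV}. Other crystallisation results rely on a length scale built into the interaction, such as a narrow well \cite{Theil,FT} or a compactly supported Fourier transform \cite{Suto}. The design of potentials with a prescribed ground state is studied in \cite{CK2}. The potentials \eqref{pot} have no length scale, and only their angular dependence can be chosen. We know of no earlier crystallisation theorem for a potential of this form in dimension three, or for an open set of profiles in any dimension $d\geq2$.

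The proof uses the linear programming bound of Cohn and Elkies \cite{CE} and Cohn and Kumar \cite{CK}. To show that $\Z^d$ is optimal it is enough to write
\begin{equation}\label{LP}
W=D+\wh G,\qquad D,G\geq0,\qquad D=G=0\ \text{ on }\Z^d\setminus\{0\}.
\end{equation}
We construct such decompositions by induction on $d$. Suppose that they exist for the restriction of $W$ to a hyperplane and for the restriction of $\wh W$ to the orthogonal line. Averaging $W$ over the shears that fix the hyperplane changes neither restriction, and it preserves homogeneity. We show that, under one scalar compatibility condition, a sufficiently spread-out average admits a decomposition \eqref{LP}. Adding its images under permutations of the coordinates makes the zeros of $D$ and $G$ isolated and non-degenerate. An interpolation argument then shows that \eqref{LP} persists for all nearby profiles, after a small deformation of the lattice.

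The profiles obtained in this way are strongly anisotropic, and we make no claim about $\Psi\equiv1$. Theorem~\ref{main} is proved in Section~\ref{sec:main} and Theorem~\ref{part} in Section~\ref{sec:part}.

\section{Preliminaries}

In this section we work in $\R^n$, $n\geq1$. We fix the notation, define $e_W$, and treat the case $n=1$.

\subsection{Notation}
We set $\wh f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}\,dx$, so that the Fourier transform is an involution on even functions, and $\langle x\rangle=(1+|x|^2)^{1/2}$. In every dimension $\chi$ is a smooth radial function with $0\leq\chi\leq1$, equal to $1$ on $B_{1/2}$ and supported in $B_1$. We put
$$
\Sigma(x):=\operatorname{dist}(x,\Z^n\setminus\{0\})^2,\qquad S(x):=\sum_{j=1}^n\sin^2(\pi x_j).
$$
Both functions are bounded, $S\leq\pi^2\Sigma$, and $\Sigma\leq C_rS$ outside $B_r$ for every $r>0$.

\subsection{Homogeneous potentials}
For $s>0$ let $\K_s(\R^n)$ be the space of real even functions that are smooth on $\R^n\setminus\{0\}$ and homogeneous of degree $-s$, with the topology of $C^\infty(\mathbb S^{n-1})$. For $s\in(0,n)$ the Fourier transform is an isomorphism of $\K_s$ onto $\K_{n-s}$, see \cite[Section~7.1]{Ho}. Hence $\K_s^+:=\{W\in\K_s: W>0,\ \wh W>0\}$ is open.

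We denote by $\RR_s(\R^n)\subset\K_s(\R^n)$ the set of potentials
\begin{equation}\label{mix}
W(x)=\int|Ax|^{-s}\,d\gamma(A),
\end{equation}
where $\gamma\neq0$ is a positive measure on $GL_n(\R)$ for which all powers of $\|A\|+\|A^{-1}\|$ are integrable. If $s<n$, the Fourier transform of $|Ax|^{-s}$ is a positive multiple of $|\det A|^{-1}|A^{-T}\xi|^{s-n}$. Therefore the Fourier transform maps $\RR_s$ onto $\RR_{n-s}$, and $\RR_s\subset\K_s^+$.

\subsection{The energy of a periodic configuration}
Let $\A$ be the space of even continuous functions with
$$
\|f\|_\A:=\sum_{k\in\Z^n}\langle k\rangle^2\sup_{k+[0,1]^n}|f|<\infty .
$$
A \emph{splitting} of $W\in\K_s(\R^n)$ is a pair $(D,G)$ of real even functions, continuous away from the origin, such that $(1-\chi)D$ and $(1-\chi)G$ belong to $\A$, $G\in L^1$, and
$$
W=D+\wh G\quad\text{on }\R^n\setminus\{0\}.
$$
Note that $W-D$ is bounded. The splitting is \emph{smooth} if $D$ and $G$ are smooth away from the origin and decrease rapidly at infinity with all their derivatives.

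Let $s<n$. Then $D\in L^1$ and $\wh W=G+\wh D$, so $(G,D)$ is a splitting of $\wh W$. A smooth splitting, depending linearly and continuously on $W$, is given by $D_*=\chi W$ and $G_*=\wh W-\wh{D_*}$. Indeed, $G_*$ is the Fourier transform of the smooth function $(1-\chi)W$, whose derivatives of order $m$ are $O(|x|^{-s-m})$. Two splittings of $W$ differ by a pair $(E,-\wh E)$ with $E,\wh E\in\A$.

A periodic configuration of density one is a set $X=\{x_1,\dots,x_m\}+\Gamma$, where $\Gamma$ is a lattice of covolume $m$ and the $x_j$ are distinct modulo $\Gamma$. Its energy is
\begin{equation}\label{ewald}
e_W(X):=\frac1m\sum_{j=1}^m\sum_{x\in X\setminus\{x_j\}}D(x-x_j)
+\sum_{\xi\in\Gamma^*\setminus\{0\}}G(\xi)\Big|\frac1m\sum_{j=1}^me^{2\pi i\xi\cdot x_j}\Big|^2-\int D-\int G,
\end{equation}
where $\Gamma^*$ is the dual lattice. As in \eqref{HN}, pairs are counted twice. Poisson's formula holds for $E$ when $E,\wh E\in\A$, and it shows that \eqref{ewald} does not depend on the splitting. If $|\det A|=1$, then $(D\circ A,G\circ A^{-T})$ is a splitting of $W\circ A$, and so
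\begin{equation}\label{cov}
e_{W\circ A}(X)=e_W(AX).
\end{equation}

\subsection{Certificates}

\begin{definition}
A \emph{certificate} for $W\in\K_s(\R^n)$ is a splitting $(D,G)$ such that $D=G=0$ on $\Z^n\setminus\{0\}$, and for every $R>0$ there is $c_R>0$ with $D,G\geq c_R\Sigma$ on $B_R\setminus\{0\}$.
\end{definition}

For $s<n$, the potential $W$ has a certificate if and only if $\wh W$ has one. The next lemma is the linear programming bound.

\begin{lemma}\label{opt}
Let $s<n$ and let $(D,G)$ be a certificate for $W$. Then
$$
e_W(X)\geq e_W(\Z^n)=-\int D-\int G
$$
for every periodic configuration $X$ of density one, with equality only for translates of $\Z^n$.
\end{lemma}

\begin{proof}
The two sums in \eqref{ewald} are non-negative, and they vanish for $X=\Z^n$. If the first one vanishes, then all differences of points of $X$ lie in $\Z^n$. Thus $\Gamma$ is a subgroup of $\Z^n$ of index $m$, and $X=x_1+\Z^n$.
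\end{proof}

Let $\Delta_1f:=\sum_j\big(f(\cdot+e_j)+f(\cdot-e_j)-2f\big)$ be the discrete Laplacian. Its Fourier multiplier is $-4S$, and it commutes with multiplication by $S$. Hence
\begin{equation}\label{SD}
\wh{S\,\Delta_1f}=S\,\Delta_1\wh f .
\end{equation}
We use this identity to improve the lower bounds at infinity.

\begin{lemma}\label{tails}
If $W\in\K_s(\R^n)$ has a certificate, then it has one such that, for some $c>0$,
\begin{equation}\label{tail}
D(x),\,G(x)\geq c\,\Sigma(x)\langle x\rangle^{-n-4}\quad\text{for all }x\neq0.
\end{equation}
\end{lemma}

\begin{proof}
Let $f$ be the convolution of $\langle x\rangle^{-n-2}$ with an even probability density whose Fourier transform is in $C_c^\infty$. Then $|x|^{n+4}\Delta_1f(x)\to4(n+2)$ as $|x|\to\infty$, and $\wh f$ is continuous with compact support. Set $E:=S\,\Delta_1(f-\wh f\,)$. Then $E\in\A$, and $\wh E=-E$ by \eqref{SD}. Moreover $|E|\leq CS$ everywhere, and $E\geq c\Sigma\langle x\rangle^{-n-4}$ outside a large ball. For small $\ep>0$ the pair $(D+\ep E,G+\ep E)$ has the required properties.
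\end{proof}

\subsection{The one-dimensional case}
The optimality of $\Z$ is classical, see \cite{Ven} and \cite[Section~9]{CK}. We need certificates with non-degenerate zeros, for all positive exponents.

\begin{lemma}\label{oned}
For every $t>0$ the potential $|x|^{-t}$ on $\R$ has a certificate.
\end{lemma}

\begin{proof}
Write $|x|^{-t}=c_t\int_0^\infty f_\mu(x)\mu^{t-1}\,d\mu$, where $f_\mu(x)=e^{-2\pi\mu|x|}$ and $c_t>0$. Let $T(x)=(1-|x|)_+$ and
$$
m(\mu):=\int T(y)e^{2\pi\mu y}\,dy=\Big(\frac{\sinh\pi\mu}{\pi\mu}\Big)^2 .
$$
For $x\geq0$ we have $f_\mu(x-y)\leq f_\mu(x)e^{2\pi\mu y}$, with equality exactly when $y\leq x$. Hence $f_\mu-T\ast f_\mu/m(\mu)$ is positive on $(-1,1)$ and zero elsewhere. Integrating in $\mu$ we get $|x|^{-t}=D+\wh G$, where $D>0$ for $0<|x|<1$, $D=0$ for $|x|\geq1$, and
$$
G(\xi)=c_t\Big(\frac{\sin\pi\xi}{\pi\xi}\Big)^2\int_0^\infty\frac{\mu^t\,d\mu}{\pi(\mu^2+\xi^2)\,m(\mu)} .
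$$
We have $\int G\leq c_t\int_0^\infty\mu^{t-1}m(\mu)^{-1}d\mu<\infty$. Also $G=O(\xi^{-4})$ at infinity, and $G\geq c\Sigma\langle\xi\rangle^{-4}$.

It remains to make $D$ positive beyond $\pm1$. Let
$$
E(x):=S(x)\,\Delta_1\frac1{1+x^2}=\sin^2(\pi x)\,\frac{2(3x^2-2)}{(x^2+1)(x^4+4)} .
$$
Then $E\geq c\Sigma\langle x\rangle^{-4}$ for $|x|\geq\frac9{10}$, while $D\geq c$ for $0<|x|\leq\frac9{10}$. By \eqref{SD}, $|\wh E(\xi)|\leq CS(\xi)e^{-2\pi|\xi|}$. So $(D+\ep E,G-\ep\wh E)$ is a certificate for small $\ep>0$.
\end{proof}

\section{Proof of the main result}\label{sec:main}

In Sections~\ref{s:shear} and~\ref{s:ind} we construct one potential with a certificate. In Section~\ref{s:open} we treat its perturbations and conclude the proof of Theorem~\ref{main}.

\subsection{Averaging over shears}\label{s:shear}
Let $d=n+1\geq2$ and $s\in(0,d)$. We write $(u,v)\in\R\times\R^n$ for the space variable and $(\xi,\eta)\in\R\times\R^n$ for the Fourier variable. We compare the two sides in the mixed variables $(u,\eta)$, by setting
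$$
\wt D(u,\eta):=\int D(u,v)e^{-2\pi iv\cdot\eta}\,dv,\qquad
\check G(u,\eta):=\int G(\xi,\eta)e^{2\pi iu\xi}\,d\xi .
$$
For even $D,G\in L^1$, the Fourier transform of $D+\wh G$ with respect to $v$ is $\wt D+\check G$.

Let $W_0\in\RR_s(\R^d)$ be even in $u$, and let $(D_*,G_*)$ be a smooth splitting of $W_0$ that is even in the first variable. Suppose that $(D',G')$ is a certificate for $W_0(0,\cdot)$ on $\R^n$ and that $(D'',G'')$ is a certificate for $\wh{W_0}(\cdot,0)$ on $\R$, both satisfying \eqref{tail}. Define
\begin{equation}\label{phipsi}
\begin{aligned}
\varphi&:=D'-D_*(0,\cdot)=\wh{G_*}(0,\cdot)-\wh{G'},\\
\psi&:=D''-G_*(\cdot,0)=\wh{D_*}(\cdot,0)-\wh{G''}.
\end{aligned}
\end{equation}
In each line the first expression controls the decay and the second shows continuity, so $\varphi,\psi\in\A$. Away from the origin,
\begin{equation}\label{phihat}
\wh\varphi=\check G_*(0,\cdot)-G',\qquad\wh\psi=\wt D_*(\cdot,0)-G'' .
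\end{equation}
Hence $\wh\varphi,\wh\psi\in\A$ as well.

\begin{prop}\label{step}
In this situation assume that
\begin{equation}\label{bal}
\int_{\R^n}\varphi\,dv+\int_\R\psi\,d\xi=0 .
\end{equation}
Then some potential in $\RR_s(\R^d)$ has a certificate.
\end{prop}

\begin{proof}
The construction is symmetric under the exchange
\begin{equation}\label{sym}
(W_0,D_*,D',G',\varphi;\,u,v)\longleftrightarrow(\wh{W_0},G_*,D'',G'',\psi;\,\eta,\xi).
\end{equation}
We give the estimates in the space variables. They do not use that $u$ is a scalar, so their counterparts under \eqref{sym} have the same proofs.

\smallskip
\emph{Step 1: a splitting that contains both certificates.}
By \eqref{bal} we may set $\kappa:=\wh\varphi(0)=-\wh\psi(0)$. Let
$$
E(u,v):=\chi(u)\varphi(v)-\wh\psi(u)\wh\chi(v)-\kappa\,\chi(u)\wh\chi(v).
$$
Then $E,\wh E\in\A$, and \eqref{sym} exchanges $E$ with $-\wh E$. The pair $D_0:=D_*+E$, $G_0:=G_*-\wh E$ is a splitting of $W_0$. Since $\wt E(0,\cdot)=\wh\varphi$ and $\wt E(\cdot,0)=-\wh\psi$, formulas \eqref{phipsi} and \eqref{phihat} give, away from the origin,
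\begin{equation}\label{match}
D_0(0,\cdot)=D',\qquad\wt D_0(\cdot,0)=G'',\qquad G_0(\cdot,0)=D'',\qquad\check G_0(0,\cdot)=G'.
\end{equation}

Put $\omega(v):=\langle v\rangle^{-n-4}$. As $W_0>0$ and $W_0-D_0$ is bounded, there is $r_0\in(0,\frac12)$ such that $D_0\geq1$ for $|u|,|v|\leq r_0$. The function $\psi$ is even and has a finite second moment, so $\wh\psi(u)-\wh\psi(0)=O(|u|^2)$. For $|u|\leq\frac12$ we have
$$
E(u,v)-E(0,v)=-\big(\wh\psi(u)-\wh\psi(0)\big)\wh\chi(v).
$$
Since $D_*$ is even in $u$, it follows that $|D_0(u,v)-D'(v)|\leq C|u|^2\omega(v)$ for $|u|\leq r_0\leq|v|$. Together with \eqref{tail} for $D'$, this yields constants $c_0,C_0>0$ such that
\begin{equation}\label{D0}
D_0(u,v)\geq\big(c_0\Sigma(v)-C_0|u|^2\big)\omega(v)\qquad\text{for }|u|\leq r_0,\ v\in\R^n .
\end{equation}

\smallskip
\emph{Step 2: a modification.}
Let $0<2b<a<r_0$, to be chosen below. Set
\begin{align*}
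P(u,\eta)&:=(1-\chi(u/a))\big(\wt D_0(u,\eta)-G''(u)\big),\\
Q(u,\eta)&:=(1-\chi(\eta/a))\big(\check G_0(u,\eta)-G'(\eta)\big).
\end{align*}
By \eqref{match}, for $|u|\leq\frac12$ the second factor of $Q$ equals
$$
\int G_*(\xi,\eta)\big(\cos(2\pi u\xi)-1\big)\,d\xi+\big(\wh\psi(u)-\wh\psi(0)\big)\chi(\eta).
$$
The first factor vanishes near $\eta=0$. So the functions $|u|^{-2}Q(u,\cdot)$, $0<|u|\leq\frac12$, are bounded in the Schwartz space. Define $K_1(u,v)$ for $|u|\leq\frac12$ by $\wt K_1=Q$. Then $K_1$ is continuous and
\begin{equation}\label{K1}
|K_1(u,v)|\leq C_a|u|^2\omega(v),
\end{equation}
where $C_a$ does not depend on $b$. Symmetrically, define $K_2(\xi,\eta)$ for $|\eta|\leq\frac12$ by $\check K_2=P$. Let
\begin{align*}
D_1(u,v)&:=\chi(u/a)D_0(u,v)+(1-\chi(u/a))G''(u)\wh\chi(v)+\chi(u/b)K_1(u,v),\\
G_1(\xi,\eta)&:=\chi(\eta/a)G_0(\xi,\eta)+(1-\chi(\eta/a))G'(\eta)\wh\chi(\xi)+\chi(\eta/b)K_2(\xi,\eta).
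\end{align*}
Both $D_1-D_*$ and $G_1-G_*$ belong to $\A$.

Suppose that $|u||\eta|<ab/4$. If $\chi(u/a)\neq1$, then $|\eta|<b/2$, so $\chi(\eta)=\chi(\eta/b)=1$. The same holds with $u$ and $\eta$ exchanged. Therefore
$$
\wt D_1-\wt D_0=-\chi(\eta/b)P+\chi(u/b)Q=-(\check G_1-\check G_0),
$$
that is,
\begin{equation}\label{cross}
\wt D_1+\check G_1=\wt D_0+\check G_0\qquad\text{a.e. on }\{|u||\eta|<ab/4\}.
\end{equation}

\smallskip
\emph{Step 3: the average.}
Fix a radial probability density $p$ on $\R^n$ such that
\begin{equation}\label{p}
\wh p\in C_c^\infty(B_1),\qquad 0<p(\tau+\tau')\leq e^{|\tau'|}p(\tau)\quad\text{for all }\tau,\tau'.
\end{equation}
One can take a multiple of $k^2\ast e^{-|\cdot|}$, with $k\neq0$ real and radial and $\wh k\in C_c^\infty(B_{1/2})$. For $0<\delta<ab/4$ define
\begin{align*}
\M f(u,v)&:=\int f\Big(u,v-\frac{u\tau}\delta\Big)p(\tau)\,d\tau,\\
\M^*g(\xi,\eta)&:=\int g\Big(\xi+\frac{\eta\cdot\tau}\delta,\eta\Big)p(\tau)\,d\tau .
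\end{align*}
The Fourier transform intertwines $\M$ and $\M^*$. For $u\neq0$, the operator $\M$ is the convolution in $v$ with the density $p_u$ obtained by dilating $p$ by the factor $|u|/\delta$. For $\eta\neq0$, the operator $\M^*$ is the convolution in $\xi$ with the one-dimensional marginal of $p$, dilated by $|\eta|/\delta$. This marginal also satisfies \eqref{p}. In the mixed variables both operators are the multiplication by $\wh p(u\eta/\delta)$, which vanishes for $|u||\eta|\geq\delta$.

Set
$$
W:=\M W_0,\qquad D:=\M D_1,\qquad G:=\M^*G_1 .
$$
Since $p$ has finite moments of all orders, $W\in\RR_s(\R^d)$. By \eqref{cross},
$$
D+\wh G=\M D_0+\wh{\M^*G_0}=W .
$$
Composition with a shear multiplies the norm of $\A$ by at most a polynomial in $|\tau|$. The same is true of the constants in the bounds $|D_*(x)|,|G_*(x)|\leq C_m|x|^{-m}$, which hold for all $x\ne0$ and $m\geq d$. Hence $D$ and $G$ are continuous away from the origin and have the required decay, and $(D,G)$ is a splitting of $W$.

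\smallskip
\emph{Step 4: positivity.}
Let $u\neq0$ and $\ell:=\min\{1,|u|/\delta\}$. We claim that
\begin{equation}\label{fill}
(\Sigma\omega)\ast p_u\geq c_1\ell^2\,\omega\ast p_u,
\end{equation}
with $c_1>0$ independent of $u$, $a$, $b$ and $\delta$. Indeed, tile $\R^n$ by cubes of side $\ell$. On each of them the mean of $\Sigma$ is at least $c\ell^2$. By \eqref{p}, the function $y\mapsto\omega(y)p_u(v-y)$ varies on each cube by at most a fixed factor. Summing over the cubes gives \eqref{fill}.

We now choose first $a$, then $b$, so that $C_0a^2\leq c_0c_1/4$ and $C_ab^2\leq c_0c_1/4$, and so that the symmetric conditions hold. Then we fix $\delta<ab/4$. As $\delta<b<a$, we have $|u|\leq a\ell$ if $|u|\leq a$, and $|u|\leq b\ell$ if $|u|\leq b$. Also $\chi(u/a)=1$ for $|u|\leq b$, and $\wh\chi\ast p_u=p_u$ for $|u|\geq a/2$. Thus \eqref{D0}, \eqref{K1} and \eqref{fill} give, for $u\neq0$,
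\begin{equation}\label{pos}
D(u,v)\geq\frac{c_0c_1}2\,\chi(u/a)\,\ell^2\,(\omega\ast p_u)(v)+(1-\chi(u/a))\,G''(u)\,p_u(v).
\end{equation}
Moreover $D(0,v)=D'(v)$, and $D(u,v)=G''(u)p_u(v)$ for $|u|\geq a$. So $D$ vanishes on $\Z^d\setminus\{0\}$, and by \eqref{pos} we have $D(u,v)\geq c_RS(u)$ on $B_R\setminus\{0\}$ for every $R$. Symmetrically, $G$ vanishes on $\Z^d\setminus\{0\}$ and $G(\xi,\eta)\geq c_RS(\eta)$ on $B_R\setminus\{0\}$.

Finally, we add the images of $W$, $D$ and $G$ under all permutations of the $d$ coordinates. We obtain a splitting of a potential in $\RR_s(\R^d)$ whose two components vanish on $\Z^d\setminus\{0\}$ and are at least $c_RS$ on $B_R\setminus\{0\}$, where $S$ now involves all $d$ variables. Both components tend to $+\infty$ at the origin, because $\RR_s\subset\K_s^+$. Hence this splitting is a certificate.
\end{proof}

\subsection{Induction on the dimension}\label{s:ind}

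\begin{prop}\label{exist}
For every $d\geq1$ and $s\in(0,d)$, some potential in $\RR_s(\R^d)$ has a certificate.
\end{prop}

\begin{proof}
The case $d=1$ is Lemma~\ref{oned}. Let $d=n+1\geq2$. By Fourier duality we may assume $s\leq d/2$. Then either $s<n$, or $s=n=1$. By the inductive hypothesis in the first case, and by Lemma~\ref{oned} in the second, there is a potential $\int|Av|^{-s}d\gamma(A)$ in $\RR_s(\R^n)$ with a certificate $(D',G')$. Let $t:=d-s$, and let $(D_t,G_t)$ be a certificate for $|\xi|^{-t}$ on $\R$. By Lemma~\ref{tails} we may assume that both satisfy \eqref{tail}. For $\lambda>0$ put
$$
W_0(u,v):=\int\big(\lambda^2u^2+|Av|^2\big)^{-s/2}\,d\gamma(A).
$$
Then $W_0\in\RR_s(\R^d)$, and $(D',G')$ is a certificate for $W_0(0,\cdot)$. By scaling, $\wh{W_0}(\xi,0)=c\lambda^{t-1}|\xi|^{-t}$ with $c>0$ independent of $\lambda$. We take $(D'',G''):=c\lambda^{t-1}(D_t,G_t)$. By Proposition~\ref{step}, it suffices to choose $\lambda$ so that \eqref{bal} holds.

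\smallskip
\emph{Case $s<n$.} Here $t>1$, so $\wh{D_*}(\cdot,0)$ and $\wh{G_t}$ are integrable on $\R$. The function $u\mapsto\int D_*(u,v)\,dv$ is continuous because $s<n$. Fourier inversion gives
$$
\int\wh{D_*}(\xi,0)\,d\xi=\int D_*(0,v)\,dv,\qquad\int\wh{G_t}\,d\xi=G_t(0):=\lim_{u\to0}G_t(u)>0 .
$$
By \eqref{phipsi}, the left-hand side of \eqref{bal} equals $\int D'-c\lambda^{t-1}G_t(0)$. This vanishes for some $\lambda>0$.

\smallskip
\emph{Case $s=n=1$.} Here $t=1$, and we can take $W_0=(\lambda^2u^2+v^2)^{-1/2}$, for which $c=1$. Let $(D_\circ,G_\circ)$ be a radial smooth splitting of $|x|^{-1}$ on $\R^2$, and choose
$$
D_*(u,v)=D_\circ(\lambda u,v),\qquad G_*(\xi,\eta)=\lambda^{-1}G_\circ(\xi/\lambda,\eta).
$$
Then $\varphi$ and $D''$ do not depend on $\lambda$. We have $G_*(\xi,0)=g(\xi/\lambda)/|\xi|$, where $g(\xi):=|\xi|G_\circ(\xi,0)$ equals $1+O(|\xi|)$ near zero and decreases rapidly. By Frullani's integral,
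$$
\int_\R\frac{g(\xi/\lambda)-g(\xi)}{|\xi|}\,d\xi=2\log\lambda .
$$
So the left-hand side of \eqref{bal} is a constant minus $2\log\lambda$, and it vanishes for some $\lambda>0$.
\end{proof}

\subsection{Perturbations of the profile}\label{s:open}
Let $Z\in\K_s(\R^d)$, with no sign condition. Using a smooth splitting $(D_*,G_*)$ in \eqref{ewald}, we see that $e_Z(A\Z^d)$ is smooth in $A\in SL_d(\R)$ and jointly continuous in $(Z,A)$. We call $Z$ \emph{critical} if its differential with respect to $A$ vanishes at the identity. If we set
$$
T(f):=\sum_{k\in\Z^d\setminus\{0\}}\nabla f(k)\otimes k,
$$
this means that $T(D_*)-T(G_*)^T$ is a multiple of the identity matrix, for one and hence for every smooth splitting. The critical potentials form a linear space.

\begin{lemma}\label{interp}
Every critical $Z$ has a smooth splitting $(D_Z,G_Z)$ such that $D_Z$, $G_Z$ and their gradients vanish on $\Z^d\setminus\{0\}$. It can be chosen so that $D_Z-\chi Z$ depends linearly and continuously on $Z$, with values in the Schwartz space.
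\end{lemma}

\begin{proof}
Start from $D_*=\chi Z$. Using bumps at the points $\pm e_j$, choose an even $E\in C_c^\infty$, depending linearly on $T(D_*)$, with $T(E)=T(D_*)$. Replace $(D_*,G_*)$ by $(D_*-E,G_*+\wh E)$. Now $T(D_*)=0$, and by criticality $T(G_*)$ is a multiple of the identity.

Fix an even $\theta\in C_c^\infty((-1,1)^d)$ with $\sum_k\theta(\cdot-k)=1$. Then $\theta=1$ near the origin, and $\wh\theta=0$ on $\Z^d\setminus\{0\}$. Let $f$ be $D_*$ or $G_*$, and write $T(f)=\tau\,\mathrm{Id}$. Define the even Schwartz function
$$
Jf(x):=\sum_{k\neq0}\big(f(k)+\nabla f(k)\cdot(x-k)\big)\theta(x-k)-\Big(\tau+\sum_{k\neq0}f(k)\Big)\theta(x).
$$
It agrees with $f$ to first order on $\Z^d\setminus\{0\}$. Since $f$ is even,
$$
\wh{Jf}(\xi)=\Big(-\tau+\sum_{k\neq0}f(k)\big(\cos(2\pi k\cdot\xi)-1\big)\Big)\wh\theta(\xi)
+\sum_{k\neq0}\frac{\sin(2\pi k\cdot\xi)}{2\pi}\,\nabla f(k)\cdot\nabla\wh\theta(\xi).
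$$
For $m\in\Z^d\setminus\{0\}$ and small $\zeta$ this gives
$$
\wh{Jf}(m+\zeta)=-\tau\,\zeta\cdot\nabla\wh\theta(m)+T(f)\zeta\cdot\nabla\wh\theta(m)+O(|\zeta|^2)=O(|\zeta|^2).
$$
Therefore $D_Z:=D_*-JD_*+\wh{JG_*}$ and $G_Z:=G_*-JG_*+\wh{JD_*}$ form a splitting with the required zeros. Each operation above is linear and continuous.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\U$ be the set of profiles of those $W\in\K_s^+(\R^d)$ for which $W\circ A$ has a certificate for some $A\in SL_d(\R)$, and set $\Lambda_\Psi:=A\Z^d$. By Lemma~\ref{opt} and \eqref{cov}, this lattice is the unique minimiser of $e_W$ up to translations.

Let $\Lambda=A\Z^d$ with $A\in SL_d(\R)$. If $W_1$ is the potential of Proposition~\ref{exist}, then $W_1\circ A^{-1}$ has its profile in $\U$ and its lattice is $\Lambda$. Certificates are preserved by sums and by the action of $GL_d(\Z)$. So we may average this potential over the finite group of orthogonal symmetries of $\Lambda$.

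It remains to show that $\U$ is open. After a linear change of variables, we consider $W_0\in\K_s^+$ with a certificate $(D,G)$ satisfying \eqref{tail}. By Lemma~\ref{opt}, the function $A\mapsto e_{W_0}(A\Z^d)$ has a strict local minimum on $SL_d(\R)$ at the identity. In particular $W_0$ is critical. For $W$ close to $W_0$, the function $A\mapsto e_W(A\Z^d)$ then has a local minimum point $A_W$, with $A_W\to\mathrm{Id}$ as $W\to W_0$. By \eqref{cov}, the potential
$$
Z:=W\circ A_W-W_0
$$
is critical, and $Z\to0$ in $\K_s$ as $W\to W_0$. Lemma~\ref{interp} and Taylor's formula give $\ep(Z)\to0$ such that
$$
|D_Z(x)|\leq\ep(Z)
\begin{cases}
|x|^{-s}&\text{if }0<|x|\leq\frac12,\\
\Sigma(x)\langle x\rangle^{-d-4}&\text{if }|x|>\frac12 .
\end{cases}
$$
The same bound holds for $G_Z$, with $d-s$ in place of $s$. Since $W_0\in\K_s^+$, we have $D\geq c|x|^{-s}$ and $G\geq c|x|^{s-d}$ for $0<|x|\leq\frac12$. Together with \eqref{tail}, this gives $|D_Z|\leq D/2$ and $|G_Z|\leq G/2$ for $W$ close to $W_0$. Hence $(D+D_Z,G+G_Z)$ is a certificate for $W\circ A_W$.
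\end{proof}

\section{Crystallisation of the confined system}\label{sec:part}

We now prove Theorem~\ref{part}. Assumption (H) is invariant under $SL_d(\R)$, so we may suppose that $\Lambda_\Psi=\Z^d$ and that $W$ has a certificate $(D,G)$. We write
$$
\vartheta:=\frac sd,\qquad\alpha:=\int D,\qquad\beta:=\int G,\qquad e:=e_W(\Z^d)=-\alpha-\beta<0 .
$$
For a kernel $K$ and a signed measure $f$ we set $K[f]:=\iint_{x\neq y}K(x-y)\,df(x)\,df(y)$. By (H), the function $W\ast\rho$ is bounded and continuous. For a positive measure $\nu$ of mass $N$, expanding the square gives the identity (see \cite{SS})
\begin{equation}\label{split}
W[\nu]+N\int V\,d\nu=N^2I(\rho)+2N\int U\,d\nu+W[\nu-N\rho].
\end{equation}

\subsection{The upper bound}
We use pieces of crystal together with a small amount of uncorrelated fluid, in the spirit of \cite{LLS}. Fix $\sigma>0$. Choose finitely many disjoint closed cubes $Q_m\subset O$, numbers $0<r_m<\min_{Q_m}\rho$, and smooth functions $0\leq\phi_m\leq1$ supported in $Q_m$, such that
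$$
\sum_mr_m^{1+\vartheta}\int\phi_m^2\geq\int\rho^{1+\vartheta}-\sigma .
$$
Call \emph{sites} the points of the sets $Q_m\cap(Nr_m)^{-1/d}\Z^d$. Since $\sum_mr_m|Q_m|<1$, there are fewer than $N$ sites for large $N$. Let $\bar\rho$ be the probability density proportional to $\rho-\sum_mr_m\phi_m$.

We place $N$ independent particles. To each site $z\in Q_m$ we attach one particle, with law $\phi_m(z)\delta_z+(1-\phi_m(z))\bar\rho$. The other particles have law $\bar\rho$. Let $\nu$ be the sum of the $N$ laws. No two of them share an atom, $W\geq0$, and $U=0$ in $O$. Taking the expectation of $H_N$ and using \eqref{split}, we obtain
$$
\min H_N\leq N^2I(\rho)+W[\nu-N\rho].
$$
Here $\nu-N\rho=\sum_mf_m+\ep_N\bar\rho$, where $f_m:=\phi_m\big(\sum_z\delta_z-Nr_m\big)$ and $\ep_N:=-\sum_m\int df_m$. By Poisson's formula, the integral of a smooth function against $f_m$ is $O(N^{-k})$ for every $k$. So $\ep_N$ and the interactions between different $f_m$ are $O(N^{-k})$. As $W\ast\bar\rho$ is bounded, we get $W[\nu-N\rho]=\sum_mW[f_m]+o(1)$.

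Fix $m$, and put $\ell:=(Nr_m)^{-1/d}$ and $g:=\phi_m(\ell\,\cdot)\big(\sum_{k\in\Z^d}\delta_k-1\big)$. Then $W[f_m]=\ell^{-s}W[g]$, and $\wh g(\xi)=\ell^{-d}\sum_{k\neq0}\wh{\phi_m}((\xi-k)/\ell)$. For a smooth splitting $(D_*,G_*)$ of $W$ we have, as $\ell\to0$,
\begin{align*}
\ell^dD_*[g]&\to\Big(\sum_{k\neq0}D_*(k)-\int D_*\Big)\int\phi_m^2,\\
\ell^d\,\wh{G_*}[g]=\ell^d\int G_*|\wh g|^2-\ell^d\sum_k\phi_m(\ell k)^2\int G_*
&\to\Big(\sum_{k\neq0}G_*(k)-\int G_*\Big)\int\phi_m^2 .
\end{align*}
By \eqref{ewald}, $W[f_m]=(Nr_m)^{1+\vartheta}\big(e\int\phi_m^2+o(1)\big)$. Since $\sigma$ is arbitrary, this proves the upper bound in \eqref{exp}.

\subsection{The lower bound}
Given distinct points $x_1,\dots,x_N$, set $h:=N^{-1/d}$, $y_i:=x_i/h$, and
$$
\mu_N:=\frac1N\sum_i\delta_{x_i},\qquad\nu:=\sum_i\delta_{y_i},\qquad\rho_N:=\rho(h\,\cdot),\qquad\F_N:=\frac1NW[\nu-\rho_N].
$$
By \eqref{split} and \eqref{EL},
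\begin{equation}\label{HF}
H_N\geq N^2I(\rho)+N^{1+\vartheta}\F_N .
\end{equation}
For $r>0$ the functions $D_r(y):=r^\vartheta D(r^{1/d}y)$ and $G_r(\xi):=r^{\vartheta-1}G(r^{-1/d}\xi)$ form a splitting of $W$, adapted to the density $r$. Their integrals are $\alpha r^{\vartheta-1}$ and $\beta r^\vartheta$.

\begin{lemma}\label{low}
Consider a sequence of configurations with $\F_N\leq0$. Then $\mu_N\to\rho$ narrowly. Let $\phi_m\geq0$ be finitely many Lipschitz functions with $\sum_m\phi_m^2=1$, let $r_m>0$, and set
$$
\E_N:=\frac1N\sum_m\sum_{i\neq j}\phi_m(x_i)\phi_m(x_j)D_{r_m}(y_i-y_j)\geq0 .
$$
Then
\begin{equation}\label{lowineq}
\liminf_{N\to\infty}(\F_N-\E_N)\geq-\sum_m\int\phi_m^2\big(\alpha r_m^{\vartheta-1}\rho^2+\beta r_m^\vartheta\rho\big)\,dx .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: removing the long-range part.}
Let $r$ range over $1$ and the numbers $r_m$, and let $L:=1+\max_r\int D_r$. Let $\zeta:=\chi(\cdot/\kappa)$, with $\kappa$ so small that $\wh W\geq2L$ on $B_\kappa$. Define $w$ by
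$$
\wh w:=(1-\zeta)\wh W+L\zeta .
$$
Then $W-w$ is bounded, $w$ decreases rapidly at infinity, and $\int w=L$. Moreover $w=D_r+\wh{G_r^\flat}$, where
$$
G_r^\flat:=G_r-\zeta(\wh W-L)=(1-\zeta)G_r+\zeta(L-\wh{D_r}).
$$
Thus $\zeta\leq G_r^\flat\leq G_r$, and $G_r^\flat$ is continuous at the origin, with value $L-\alpha r^{\vartheta-1}$. Put $f:=\nu-\rho_N$ and $\ep_\kappa:=\int\zeta\wh W$. The Fourier transform of $W-w$ lies between $\frac12\zeta\wh W$ and $\zeta\wh W$, so
\begin{equation}\label{short}
N\F_N\geq w[\nu]-2\int\rho_N\,(w\ast\nu)+w[\rho_N]+\frac12\int\zeta\wh W|\wh f|^2-N\ep_\kappa .
\end{equation}

\smallskip
\emph{Step 2: a priori bounds.}
In this step constants may depend on $\kappa$. Let $n_k$ be the number of points $y_i$ in $k+[0,1)^d$, and let $Y:=N^{-1}\sum_kn_k^2$. Convolving $\nu$ with a positive function whose Fourier transform is supported in $B_{\kappa/2}$, we see that $\int\zeta|\wh\nu|^2\geq cNY$. Taking $r=1$ we get
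$$
w[\nu]\geq D[\nu]+cNY-\beta N .
$$
Let $q'$ be the exponent conjugate to $q$. By (H) we have $sq'<d$, so the $L^{q'}$ norms of $w$ on unit cubes are summable. Young's and H\"older's inequalities for sequences give
\begin{equation}\label{Lq}
\|w\ast\nu\|_{L^{q'}}\leq C\Big(\sum_kn_k^{q'}\Big)^{1/q'}\leq CN^{1/q'}Y^{1/q}.
\end{equation}
The second term on the right of \eqref{short} is therefore at least $-CNY^{1/q}$. The third is non-negative, because $\wh w\geq0$. Since $\F_N\leq0$, we conclude that
\begin{equation}\label{apriori}
Y\leq C,\qquad D[\nu]\leq CN,\qquad\int\zeta\wh W|\wh f|^2\leq CN .
\end{equation}
If $\wh\phi\in C_c^\infty$, then $\wh W\geq ch^{s-d}$ on the support of $\wh\phi(\cdot/h)$. By the last bound and the Cauchy-Schwarz inequality, $\int\phi\,d(\mu_N-\rho)=O(h^{(d-s)/2})$. Hence $\mu_N\to\rho$ narrowly.

By \eqref{Lq}, the functions $(w\ast\nu)(\cdot/h)$ are bounded in $L^{q'}$, and they converge to $L\rho$ in distributions. So $N^{-1}\int\rho_N(w\ast\nu)\to L\int\rho^2$. The quantity $N^{-1}w[\rho_N]$ has the same limit. Thus \eqref{short} yields
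\begin{equation}\label{short2}
\F_N\geq\frac1Nw[\nu]-L\int\rho^2-\ep_\kappa-o(1).
\end{equation}

\smallskip
\emph{Step 3: localisation.}
We have
\begin{equation}\label{IMS}
1-\sum_m\phi_m(x_i)\phi_m(x_j)=\frac12\sum_m\big(\phi_m(x_i)-\phi_m(x_j)\big)^2\leq Ch^2|y_i-y_j|^2,
\end{equation}
and $|y|^2|w(y)|\leq C\big(D(y)+\langle y\rangle^{-d-1}\big)$. With $\nu_m:=\sum_i\phi_m(x_i)\delta_{y_i}$, the bounds \eqref{apriori} therefore give $w[\nu]=\sum_mw[\nu_m]+O(h^2N)$. For each $m$,
$$
\frac1Nw[\nu_m]\geq\frac1ND_{r_m}[\nu_m]+\int G^\flat_{r_m}(h\xi)\,|\wh{\phi_m\mu_N}(\xi)|^2\,d\xi-\beta r_m^\vartheta\int\phi_m^2\,d\mu_N .
$$
By Fatou's lemma and Plancherel's theorem, the lower limit of the middle term is at least $(L-\alpha r_m^{\vartheta-1})\int\phi_m^2\rho^2$. We sum over $m$ and insert the result in \eqref{short2}. The terms containing $L$ cancel, and we obtain \eqref{lowineq} up to the error $\ep_\kappa$. This error tends to zero with $\kappa$.
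\end{proof}

Let $(x_1,\dots,x_N)$ minimise $H_N$ up to $o(N^{1+\vartheta})$. By the upper bound and \eqref{HF},
\begin{equation}\label{upF}
\limsup_{N\to\infty}\F_N\leq e\int\rho^{1+\vartheta}<0,
\end{equation}
so Lemma~\ref{low} applies. Given $\sigma\in(0,\frac12)$, take any compact set $K\subset O$ with $\int_{O\setminus K}(\rho+\rho^2)\leq\sigma$. Choose the family $(\phi_m,r_m)$ as follows. The function $\phi_0$ vanishes on $K$, and $r_0=1$. For $m\geq1$ the function $\phi_m$ has compact support in $O$, and $|\rho/r_m-1|\leq\sigma$ on this support. Then \eqref{lowineq} gives
\begin{equation}\label{final}
\liminf_{N\to\infty}(\F_N-\E_N)\geq e\int\rho^{1+\vartheta}-C\sigma,
\end{equation}
with $C$ independent of $\sigma$ and $K$. Since $\E_N\geq0$, this completes the proof of \eqref{exp}. Comparing \eqref{upF} and \eqref{final}, we also get
\begin{equation}\label{excess}
\limsup_{N\to\infty}\E_N\leq C\sigma .
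\end{equation}

\subsection{Convergence to the lattice}
Here we measure distances in the maximum norm. Fix $R\geq1$ and $\ep\in(0,\frac1{10})$. We call a particle $x_i$ \emph{good} if $x_i\in O$ and every $z_{ij}$ with $j\neq i$ and $|z_{ij}|\leq R+1$ is within $\ep$ of $\Z^d\setminus\{0\}$. Otherwise we call it \emph{bad}.

We first show that there are $o(N)$ bad particles. Fix a compact set $K_0\subset O$, and take $K\supset K_0$ above. Let $x_i\in K_0$ be bad, and let $j$ be an index that violates the definition. If $\sigma$ is small in terms of $R$ and $\ep$, then for every $m$ with $\phi_m(x_i)>0$ we have
$$
D_{r_m}(y_j-y_i)=r_m^\vartheta\,D\big((r_m/\rho(x_i))^{1/d}z_{ij}\big)\geq c,
$$
where $c>0$ depends only on $D$, $\rho$, $K_0$, $R$ and $\ep$. By \eqref{IMS}, the index $i$ contributes at least $c/2$ to $N\E_N$ for large $N$. As $\sigma$ in \eqref{excess} is arbitrary, $K_0$ contains $o(N)$ bad particles. Since $\mu_N\to\rho$ and $K_0$ is arbitrary, the claim follows.

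It remains to show that few good particles see a lattice point that is occupied twice, or not at all. Let $Q\subset O$ be a closed cube on which $|\rho/r-1|\leq\ep$ for some $r>0$, and put $\ell:=(Nr)^{-1/d}$. A good particle in $Q$ is at distance at least $(1-2\ep)\ell$ from every other particle. In particular only $o(N)$ good particles of $Q$ lie within $3(R+1)\ell$ of $\partial Q$, and we disregard them. Also, any point is within $3(R+1)\ell$ of at most $C_R$ good particles of $Q$.

Suppose that $x_i\in Q$ is good and that two of the $z_{ij}$ are within $\ep$ of the same $k\in\Z^d$, with $|k|\leq R$. The two corresponding particles are closer than $(1-2\ep)\ell$, so they are bad. Hence this happens for $o(N)$ indices $i$.

Now consider the open cubes of side $(1-2\ep)\ell$ centred at the good particles of $Q$. They are disjoint, and there are at least $(1-\ep)Nr|Q|-o(N)$ of them. So they cover $Q$ up to a set of measure at most $C\ep|Q|+o(1)$. Suppose that a good particle $x_i\in Q$ has a \emph{vacancy}, that is, a point $k\in\Z^d$ with $|k|\leq R$ and no $z_{ij}$ within $\ep$ of it. Then all the $z_{ij}$ are at distance at least $1-\ep$ from $k$. Thus the cube of side $\ell/2$ centred at $x_i+(N\rho(x_i))^{-1/d}k$ is entirely uncovered. Each point belongs to at most $C_R$ such cubes. Comparing volumes, we see that at most $C_R\,\ep N\int_Q\rho+o(N)$ good particles of $Q$ have a vacancy.

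Finitely many disjoint cubes $Q$ of this kind carry all of the mass of $\rho$ but an arbitrarily small part. So only $o(N)$ particles see a double occupation, and at most $C_R\,\ep N+o(N)$ particles have a vacancy. A vacancy for one value of $\ep$ is a vacancy for all smaller values. Therefore the number of particles with a vacancy is $o(N)$ too, and Theorem~\ref{part} is proved. \qed

\end{document}
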